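\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{On the Rate of Convergence of Weak Euler Approximation\\ for Controlled SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exact order of convergence of the weak Euler approximation is found for optimally controlled diffusions. For a non-degenerate equation with $\beta$-H\"older coefficients, $0<\beta\le2$, the order is $\beta/2$. In particular, problems with smooth data converge with order one, however irregular the optimal control may be. For Lipschitz data the order is $1/2$ without any non-degeneracy, which improves the orders $1/6$ of Krylov and $1/4$ of Jakobsen, Picarelli and Reisinger. The same estimates hold for piecewise constant policies, and none of the exponents can be increased.
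\end{abstract}

\section{Introduction}

This paper studies the weak Euler approximation of SDEs whose coefficients depend on a control. Fix $T>0$ and a compact metric space $A$. On a filtered probability space with a Wiener process $W$, consider the $d$-dimensional equation
\begin{equation}\label{sde}
X_s=x+\int_t^s b(a_r,X_r)\,dr+\int_t^s\sigma(a_r,X_r)\,dW_r,\qquad s\in[t,T],
\end{equation}
where the control $a_r$ is progressively measurable with values in $A$. The value function is
\begin{equation}\label{value}
V(t,x)=\sup\E\Big[\int_t^T f(a_s,X_s)\,ds+g(X_T)\Big],
\end{equation}
the supremum being taken over all filtered spaces, controls and solutions to (\ref{sde}). The functions $\sigma,b,f,g$ are bounded and continuous.

Quantities of the form (\ref{value}) arise in portfolio optimization and in pricing under uncertain volatility, and they are usually computed after a discretization of time (see \cite{KD01}). Let $\delta=T/n$. The \emph{weak Euler approximation} of $V(k\delta,\cdot)$ is the optimal value $v^E_k$ of the controlled Euler chain. It is given by $v_n^E=g$ and
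\begin{equation}\label{euler}
v^E_k(x)=\max_{a\in A}\Big\{\delta f(a,x)+\E v^E_{k+1}\big(x+b(a,x)\delta+\sigma(a,x)W_\delta\big)\Big\}.
\end{equation}
One can also keep equation (\ref{sde}) and allow only controls that are constant on each interval $[k\delta,(k+1)\delta)$. The optimal value $v_k^P\le V(k\delta,\cdot)$ over these \emph{piecewise constant policies} satisfies $v_n^P=g$ and
\begin{equation}\label{pc}
v^P_k(x)=\max_{a\in A}\E\Big[\int_{k\delta}^{(k+1)\delta}f(a,X_s)\,ds+v^P_{k+1}(X_{(k+1)\delta})\Big],
\end{equation}
where $X$ starts from $x$ at time $k\delta$ and uses the constant control $a$. An approximation has order $\kappa$ if its error is at most $C\delta^\kappa$.

When $A$ is a single point, (\ref{euler}) is the usual weak Euler approximation. It has order one for smooth data, by the work of Milstein \cite{Mi86} and Talay \cite{Ta84}. Mikulevi\v{c}ius and Platen \cite{MP91} treated non-degenerate diffusions with $\beta$-H\"older coefficients. Mikulevi\v{c}ius and Zhang \cite{MZ10} obtained the order $(\beta/\alpha)\wedge1$ for equations whose main part has order $\alpha\in(0,2]$, which is $(\beta/2)\wedge 1$ for diffusions. Later results for irregular coefficients include \cite{KM17,Ho22,JM26}. The proofs in \cite{MP91,MZ10} use the fact that the solution of the backward Kolmogorov equation belongs to $C^{\alpha+\beta}$.

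With a control, the Kolmogorov equation becomes the Bellman equation. Even for smooth non-degenerate data, the general theory gives only $V\in C^{2+\beta_0}$ with a small $\beta_0>0$, so the classical argument gives only the order $\beta_0/2$. Krylov \cite{Kr99,Kr00} avoided the need for regularity by shaking the coefficients and mollifying. For Lipschitz data, possibly degenerate, he proved in \cite{Kr99} that piecewise constant policies have order $1/6$. Jakobsen, Picarelli and Reisinger \cite{JPR19} raised this to $1/4$, which to our knowledge is the best general result for (\ref{euler}) and (\ref{pc}). General monotone schemes are treated in \cite{BJ07}. For finite differences with mesh $h$, Krylov obtained the error $h^{1/2}$ in \cite{Kr05}, and $h^{2/3}$ for non-degenerate elliptic equations in \cite{Kr14}. Under the scaling $h=\delta^{1/2}$ these correspond to the orders $1/4$ and $1/3$. Sharper bounds for certain finite-difference schemes with coefficients independent of $x$ are due to Dong and Krylov \cite{DK06}. Computations with piecewise constant policies, on the other hand, show order one \cite{RF16}.

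We prove that the order $(\beta/2)\wedge1$ of the linear theory holds for every non-degenerate control problem, that the order $1/2$ holds for degenerate problems with Lipschitz data, and that these orders are exact.

The starting point is Krylov's observation that averages of supersolutions are supersolutions. Two ideas are added to it. First, we do not estimate the consistency error of the scheme. For frozen coefficients, the generator applied to a suitable average of a function equals, exactly, a signed average of its one-step defects. A further average against a slowly varying weight makes the kernel nonnegative. This permits mollification at the scale $\delta^{1/2}$ of a single step. Second, the freezing of coefficients produces third derivatives for which no bound is available. We absorb them by subtracting a small convex function of the Hessian, in the spirit of Bernstein's method. Only equations without jumps and uniform time grids are considered.

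Section 2 contains the assumptions and results. Supersolutions are constructed in Section 3, and the proofs are completed in Section 4.

\section{Notation and Main Results}

\subsection{Notation}

Euclidean norms of vectors and matrices are denoted by $|\cdot|$, and $\jp y=(1+|y|^2)^{1/2}$. We write $\nabla u$ and $\partial^2u$ for the gradient and the Hessian in $x$, and put $B=\sigma\sigma^*$. Let
\[
|u|_\beta=\sup|u|+\sup_{x\ne y}\frac{|u(x)-u(y)|}{|x-y|^\beta}\quad(0<\beta\le1),\qquad
|u|_\beta=\sup|u|+|\nabla u|_{\beta-1}\quad(1<\beta\le2).
\]

Points of $\R^{1+d}$ are written $z=(t,x)$ and $\zeta=(s,y)$. A finite signed measure $k$, or its density, is identified with the operator
\[
ku(z)=\int u(z+\zeta)\,k(d\zeta).
\]
Its \emph{symbol} is $\hat k(\tau,\xi)=\int e^{i\tau s+i(\xi,y)}k(ds,dy)$. Composition of operators corresponds to convolution of measures. Kernels on $\R$ act in $t$, and kernels on $\R^d$ act in $x$.

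The letter $C$ denotes constants depending only on $d$, $T$ and the constants $\beta,\mu,K$ below. Similarly, $\cK$ denotes a nonnegative measure on $\R^d$ with finite moments of all orders, depending only on the same quantities. Both may change from line to line.

\subsection{Assumptions and Main Result}

Let $\beta\in(0,2]$ and $\mu,K>0$. The assumptions are as follows.

\medskip
\noindent\textbf{A1} For all $a\in A$ and $x,\xi\in\R^d$, $\ (B(a,x)\xi,\xi)\ge\mu|\xi|^2$.

\medskip
\noindent\textbf{A2}($\beta$) For all $a\in A$, $\ |\sigma(a,\cdot)|_\beta+|b(a,\cdot)|_\beta+|f(a,\cdot)|_\beta+|g|_2\le K$.

\begin{theorem}\label{main}
Let $\beta\in(0,2]$, and assume \textup{A1} and \textup{A2($\beta$)}. There is a constant $C=C(d,T,\beta,\mu,K)$ such that for all $n\ge1$, $0\le k\le n$ and $x\in\R^d$,
\[
|V(k\delta,x)-v^E_k(x)|+|V(k\delta,x)-v^P_k(x)|\le C\delta^{\beta/2}.
\]
\end{theorem}

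\begin{remark}
\begin{enumerate}
\item If the data are bounded together with two derivatives in $x$, both approximations have order one.
\item The constant does not depend on $A$ or on any modulus of continuity in $a$. The control may act on both the drift and the diffusion matrix.
\item When $A$ is a single point, we recover on uniform grids the order found in \cite{MZ10} for diffusions.
\end{enumerate}
\end{remark}

\subsection{Degenerate Equations and Optimality}

For $\beta=1$, non-degeneracy is not needed. Here we also allow dependence on time, as in \cite{JPR19}. The coefficients in (\ref{euler}) are then evaluated at time $k\delta$.

\medskip
\noindent\textbf{A3} We have $|g|_1\le K$, and each $\phi\in\{\sigma,b,f\}$ satisfies
\[
|\phi|\le K,\qquad|\phi(a,t,x)-\ph(a,s,y)|\le K\big(|t-s|^{1/2}+|x-y|\big).
\]

\begin{theorem}\label{deg}
Assume \textup{A3}. There is a constant $C=C(d,T,K)$ such that for all $n\ge1$, $0\le k\le n$ and $x\in\R^d$,
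\[
|V(k\delta,x)-v^E_k(x)|+|V(k\delta,x)-v^P_k(x)|\le C\delta^{1/2}.
\]
\end{theorem}

Neither theorem holds with a larger exponent.

\begin{proposition}\label{sharp}
Let $\beta\in(0,2]$, $n\ge10$, $\delta\le1$ and $\lambda=\delta^{1/2}/4$. Take
\[
d=1,\quad A=[1,3],\quad\sigma(a,x)=\sqrt a,\quad b=g=0,\quad f(a,x)=\lambda^\beta\cos(x/\lambda).
\]
Then \textup{A1} and \textup{A2($\beta$)} hold with absolute constants, as does \textup{A3} if $\beta=1$, and
\[
V(0,0)-\max\{v^E_0(0),v^P_0(0)\}\ge T\delta^{\beta/2}/128.
\]
\end{proposition}

\begin{remark}
The function $f$ in Proposition \ref{sharp} depends on $\delta$, so the statement concerns the worst case over the class. For $v^P$ one fixed problem suffices. If $X$ is a Brownian motion, $A=[0,\pi]$, $g=0$ and $f(a,x)=-|\sin(x-a)|^\beta$, then $V=0$ and $v_0^P\le-\delta^{\beta/2}/C$.
\end{remark}

\section{Bellman Equation}

The following known result is all the regularity that we need.

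\begin{lemma}\label{reg}
Assume \textup{A1} and \textup{A2($\beta$)}. Then $V$ is continuous on $[0,T]\times\R^d$. For $t<T$ it is of class $C^{1,2}$, satisfies $|\partial_tV|+|\nabla V|+|\partial^2V|\le C$, and solves
\begin{equation}\label{bell}
\partial_tV+\max_{a\in A}\Big\{\tfrac12\operatorname{tr}(B\,\partial^2V)+(b,\nabla V)+f\Big\}=0 .
\end{equation}
\end{lemma}

\begin{proof}
We use the Evans--Krylov estimate \cite{Ev82,Kr87} in its version for H\"older coefficients \cite{Sa89,Wa92}. For some $\beta_0\in(0,\beta\wedge1)$ it states the following. If $u$ is a classical solution to (\ref{bell}) in $[t,t+r^2)\times\{y:|y-x|<r\}$, with $r^2\le T$, then the scale-invariant parabolic $C^{\beta_0}$ norms of $\partial_tu$ and $\partial^2u$ in the cylinder of radius $r/2$ are at most
\[
C\big(r^{-2}\sup|u|+\sup_a|f(a,\cdot)|_{\beta_0}\big).
\]

For smooth data there is a bounded classical solution $u$ with $u(T,\cdot)=g$ (see \cite[Section 6.4]{Kr87}). The maximum principle gives $|u-g|\le C(T-t)$. Subtract from $u$ the tangent plane of $g$ at $x$, which only adds $(b,\nabla g(x))$ to $f$, and apply the estimate with $r^2=T-t$. This bounds $\partial_tu$ and $\partial^2u$, and then $\nabla u$ by interpolation. Mollifying general data and passing to the limit gives a solution $u$ with the stated properties.

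It\^o's formula shows that $V\le u$. Equality is attained by a Borel feedback that realizes the maximum in (\ref{bell}). The corresponding SDE has a weak solution by \cite[Theorem 2.6.1]{Kr80}.
\end{proof}

We now make the time step equal to one. Put $\ell=\delta^{1/2}$. All values are bounded, so we may assume that $\ell\le1$ is as small as we like, depending on $d,T,\beta,\mu,K$. Replace $V$, $v_k$ and $g$ by
\[
\ell^{-2}V(\ell^2t,\ell x),\qquad \ell^{-2}v_k(\ell x),\qquad \ell^{-2}g(\ell x),
\]
keeping the same names. The time interval becomes $[0,n]$ with $n=T\ell^{-2}$, and the bound to be proved in Theorem \ref{main} becomes $C\ell^{\beta-2}$.

Write
\[
Ju=(\partial^2u,\ \ell\nabla u,\ 1),\qquad J_0u=(\partial^2u,\ \ell\nabla u,\ 0).
\]
For a constant vector $c=(\frac12B,b,f)$ with $B\ge0$, let $P^c_s$ be the Gaussian law with mean $s\ell b$ and covariance $sB$. Define
\[
\cL^cu=\partial_tu+c\cdot Ju,\qquad \cH^cu(t,x)=P_1^cu(t+1,x)-u(t,x)+f .
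\]
With $c(a,x)=(\frac12B,b,f)(a,\ell x)$, Lemma \ref{reg} and (\ref{euler}) become
\begin{equation}\label{scaled}
\max_a\cL^{c(a,x)}V(t,x)=0,\qquad|\partial_tV|+|JV|\le C,\qquad\max_a\cH^{c(a,x)}v^E(k,x)=0 .
\end{equation}

Under A2($\beta$), for fixed $a$ and $x$,
\begin{equation}\label{taylor}
\begin{gathered}
c(a,x+y)-c(a,x)=\ell\sum_{i=1}^dy_ic_i+\varrho(y),\qquad|c_i|\le C,\\
|\varrho(y)|+|c(a,x+y)-c(a,x)|^2\le C\ell^\beta|y|^\beta .
\end{gathered}
\end{equation}
If $\beta\le1$ we take $c_i=0$. If $\beta>1$ we also have $|\nabla\varrho(y)|\le C\ell^\beta\jp y$.

\subsection{Equation with Constant Coefficients}

Fix an even Schwartz probability density $\theta$ on $\R$ whose symbol vanishes outside $[-\frac12,\frac12]$. For example, take the normalized square of the Fourier transform of a real even smooth function supported in $[-\frac14,\frac14]$. Put $\Theta(s,y)=\theta(s)\theta(y_1)\cdots\theta(y_d)$. Let $\gamma$ be the centered Gaussian density on $\R^d$ with covariance $\frac\mu2\mathrm{Id}$.

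The next lemma recovers the generator from one step of the scheme.

\begin{lemma}\label{inv}
Let $|c|\le C$, let $\ell$ be small, and let $v$ be measurable on $\R^{1+d}$ with at most linear growth.
\begin{itemize}
\item[\textup{(i)}] There is a real Schwartz function $S^c$ on $\R^{1+d}$ with integral one such that
\[
\cL^c\Theta v=S^c\cH^cv .
\]
\item[\textup{(ii)}] If $B\ge\mu\,\mathrm{Id}$, there is a real Schwartz function $R^c$ on $\R^{1+d}$ with integral one such that
\[
\cL^c\gamma\theta v=R^c\cH^c\theta v .
\]
The kernel $R_1^c$ of $J_0R^c$ satisfies $\int R_1^c(s,y)\,dy=0$. The functions $\ell^{-1}\int y_iR^c(s,y)\,dy$ and $\ell^{-1}\int y_iR_1^c(s,y)\,dy$ are Schwartz functions of $s$.
\end{itemize}
The kernels do not depend on $v$. All the Schwartz seminorms are bounded uniformly in $c$ and $\ell$.
\end{lemma}

\begin{proof}
The linear parts of $\cL^c$ and $\cH^c$ have the symbols $\psi$ and $e^\psi-1$, where
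\[
\psi(\tau,\xi)=i\tau+i\ell(b,\xi)-\tfrac12(B\xi,\xi).
\]
The function $\varphi(p)=p/(e^p-1)$ is holomorphic except at the nonzero multiples of $2\pi i$, and $\varphi(0)=1$.

(i) For small $\ell$ we have $|\operatorname{Im}\psi|\le2$ on the support of $\hat\Theta$. Put $\hat S^c=\hat\Theta\,\varphi(\psi)$. This function is smooth and compactly supported, and $\hat S^c\,(e^\psi-1)=\psi\,\hat\Theta$. The constant $f$ is preserved because $\hat S^c(0)=1$.

(ii) Let $\chi$ be smooth, even, supported in $[-1,1]$ and equal to one on $[-\frac12,\frac12]$. Put
\[
\hat R^c=\chi(\tau)\,\hat\gamma(\xi)\,\varphi(\psi).
\]
Suppose that $|\tau|\le1$ and $\ell|b|\le1$. Then $|\operatorname{Im}\psi|\le2$ if $|\xi|\le1$, and $\operatorname{Re}\psi\le-\mu/2$ if $|\xi|>1$. In both regions every derivative of $\varphi$ has at most linear growth. Hence $\hat R^c$ is a Schwartz function, uniformly in $c$ and $\ell$. The identity follows from $\hat R^c\,(e^\psi-1)\hat\theta=\psi\hat\gamma\hat\theta$.

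Finally,
\[
\nabla_\xi\hat R^c(\tau,0)=i\ell b\,\chi(\tau)\varphi'(i\tau),\qquad \hat R_1^c=(-\xi\otimes\xi,\ i\ell\xi,\ 0)\,\hat R^c .
\]
These formulas give the assertions about the integrals in $y$.
\end{proof}

The kernels $S^c$ and $R^c$ need not be nonnegative. We correct this with a weight. Set
\[
\eta=\beta/16,\qquad q=d+1+(2d+6)(2+1/\eta),
\]
taking $\beta=1$ under A3. For $N\ge1$, let $m_0(s)$ and $m_1(y)$ be the probability densities proportional to $\jp{s/N}^{-q}$ and $\jp{y/N}^{-q}$, and let $m(s,y)=m_0(s)m_1(y)$. Write $\|k\|=\int(1+|\zeta|)^{2q}|k|(d\zeta)$.

\begin{lemma}\label{weight}
\begin{itemize}
\item[\textup{(i)}] We have $|k|*m\le\|k\|\,m$. If $k$ has total mass one, then
\[
|k*m-m|\le N^{-1}\|k\|\,m .
\]
\item[\textup{(ii)}] If $\phi\in C^1(\R^d)$ is bounded and $\bar\phi=\int m_1\phi\,dy$, then
\[
\int m_1\jp y^2|\phi-\bar\phi|\,dy\le C(d,q,N)\int m_1\jp y^{d+3}|\nabla\phi|\,dy .
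\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $\jp{y+y'}\le\jp y(1+|y'|)$,
\begin{equation}\label{ratio}
(1+|\zeta'|/N)^{-2q}\le\frac{m(\zeta-\zeta')}{m(\zeta)}\le(1+|\zeta'|/N)^{2q}.
\end{equation}
By convexity, $(1+|\zeta'|/N)^{2q}-1\le N^{-1}(1+|\zeta'|)^{2q}$. Integration against $|k|(d\zeta')$ gives both bounds.

(ii) Let $\phi_0$ be the mean of $\phi$ over the unit ball. For $r\ge1$, the Poincar\'e inequality on the ball of radius $r$ gives
\[
\int_{|y|<r}|\phi-\phi_0|\,dy\le Cr^{d+1}\int_{|y|<r}|\nabla\phi|\,dy .
\]
Multiply by $r^{2-q}$ and sum over $r=1,2,4,\dots$. This proves the claim with $\phi_0$ in place of $\bar\phi$. It remains to note that $|\phi_0-\bar\phi|\le\int m_1|\phi-\phi_0|\,dy$.
\end{proof}

Fix $N=2\sup_{c,\ell}\|R^c\|$ for the proof of Theorem \ref{main}, and $N=2\sup_{c,\ell}\|S^c\|$ for that of Theorem \ref{deg}. From now on constants may depend on $N$. As in (\ref{ratio}), a weight $\jp y^jm$ or $\jp y^jm_1$ increases by at most a constant factor under a unit shift or under convolution with a measure $\cK$. Also, $|\nabla m_1|+|\partial^2m_1|\le Cm_1$.

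\subsection{A Supersolution of the Euler Recursion}

\begin{proposition}\label{upper}
Assume \textup{A1} and \textup{A2($\beta$)}. Then $v^E_k\le V(k,\cdot)+C\ell^{\beta-2}$ for $0\le k\le n$.
\end{proposition}

\begin{proof}
Put $U=\gamma V$ and $F=JU$. By (\ref{scaled}), $F$ and its first two derivatives in $x$ are bounded by $C$. For a small $\varepsilon>0$, let
\[
w=m_1\big(U-\varepsilon|F|^2\big),
\]
where $m_1$ acts as an operator. Since $m_1$ and $\gamma$ are even, $|w-V|\le C$. We claim that
\begin{equation}\label{dsuper}
\cH^{c(a,x)}w(k,x)\le C\ell^\beta,\qquad 0\le k<n .
\end{equation}
Given this, backward induction yields $v_k^E\le w(k,\cdot)+C+C\ell^\beta(n-k)$, which proves the proposition.

Fix $a,x,k$, and let $c=c(a,x)$. By It\^o's formula,
\begin{equation}\label{ito}
\cH^cw(k,x)=\int_0^1\!\!\int\pi_s(y)\,\cL^c\big(U-\varepsilon|F|^2\big)(k+s,x+y)\,dy\,ds,\qquad\pi_s=m_1*P_s^c .
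\end{equation}
The density $\pi_s$ is comparable with $m_1$ and has mean $s\ell b$. Its first two derivatives are bounded by $C\pi_s$. Fix $s<1$. In what follows, $F$ and $r=\cL^cU$ are evaluated at $(k+s,x+y)$.

By (\ref{scaled}) and (\ref{taylor}),
\[
\cL^cV(k+s,x+y)\le-\ell\sum_iy_i\,c_i\cdot JV(k+s,x+y)+C\ell^\beta|y|^\beta .
\]
Apply $\gamma$ and use $y_i\gamma(y)=-\frac\mu2\partial_i\gamma(y)$. This gives
\begin{equation}\label{r}
r\le-\ell\sum_iy_i\,c_i\cdot F+C\ell|\nabla F|+C\ell^\beta\jp y^2 .
\end{equation}

The coefficients of $\cL^c$ are constant, so
\[
\cL^c\big(U-\varepsilon|F|^2\big)=r-2\varepsilon F\cdot J_0r-\varepsilon\sum_{i,j}B^{ij}\,\partial_iF\cdot\partial_jF .
\]
Let $J_0^*$ be the formal adjoint of $J_0$. After integration by parts, the inner integral in (\ref{ito}) is at most
\[
\int\nu r\,dy-\varepsilon\mu\int\pi_s|\nabla F|^2dy,\qquad\nu=\pi_s-2\varepsilon J_0^*(\pi_sF).
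\]
Fix $\varepsilon$ so small that $0\le\nu\le2\pi_s$. The second-order part of $J_0^*$ does not contribute to first moments, and its first-order part carries a factor $\ell$. Hence $|\int y\nu\,dy|\le C\ell$.

Now integrate (\ref{r}) against $\nu$, splitting $F$ into its $m_1$-mean and the remainder. Lemma \ref{weight}(ii) and the Cauchy--Schwarz inequality give
\[
\int\nu r\,dy\le C\ell^\beta+C\ell\Big(\int\pi_s|\nabla F|^2dy\Big)^{1/2}.
\]
Since $\ell^2\le\ell^\beta$, Young's inequality proves (\ref{dsuper}).
\end{proof}

\subsection{A Supersolution of the Bellman Equation}

The opposite inequality is the main difficulty. We prove it first for an average of the discrete value. No regularity of the discrete value in $x$ is assumed.

For $B\ge\mu\,\mathrm{Id}$ we factor $P_1^c=\tilde P^c\gamma$, where $\tilde P^c$ is Gaussian with covariance $B-\frac\mu2\mathrm{Id}$. The density of $\tilde P^c$ and its first derivatives in $y$ and in $c$ are bounded by $Ce^{-|y|}$.

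\begin{proposition}\label{lower}
Assume \textup{A1} and \textup{A2($\beta$)}. Let $v$ be measurable on $\R^{1+d}$, and put
\[
u=\theta v,\qquad U=\gamma u,\qquad F=JU .
\]
Suppose that:
\begin{itemize}
\item[\textup{(a)}] $v$ is the sum of a function of $t$ and a function bounded by $C\ell^{-2}$; moreover, $v(n,\cdot)=g$ and $|v(t,x)-v(s,x)|\le C(1+|t-s|)$;
\item[\textup{(b)}] $\cH^{c(a,x)}u(t,x)\le\cK\big(\ell|\nabla F|+\ell^\beta|F|\big)(t+1,x)$ for all $a,t,x$.
\end{itemize}
Then $V\le mU+C\ell^{\beta-2}$ on $[0,n]\times\R^d$.
\end{proposition}

\begin{proof}
By (a), $F$ is smooth with bounded derivatives, and
\begin{equation}\label{Fb}
1\le|F|\le C\ell^{-2},\qquad|\partial_tF|\le C .
\end{equation}
Let $\Phi(p)=|p|-|p|^{1-\eta}$. For $|p|\ge1$, the radial eigenvalue of its Hessian is $\eta(1-\eta)|p|^{-1-\eta}$, and the other eigenvalues are at least $\eta/|p|$. Thus
\begin{equation}\label{Phi}
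0\le\Phi(p)\le|p|,\qquad|\Phi'(p)|\le1,\qquad\Phi''(p)\ge\tfrac\eta2|p|^{-1-\eta}\,\mathrm{Id}.
\end{equation}
Fix $\varepsilon>0$ with $\varepsilon\sup_{c,\ell}\|R_1^c\|\le\frac12$, and define
\[
w=m\big(U-\varepsilon\Phi(F)\big),
\]
where $m$ acts as an operator.

In Steps 1--3 we fix $a$ and $z=(t,x)$, and let $c=c(a,x)$. Under integrals in $\zeta=(s,y)$, the functions $F$ and $\nabla F$ are evaluated at $z+\zeta$. Put
\begin{gather*}
\bar F(s)=\int m_1F\,dy,\qquad M=\Big|\int mF\,d\zeta\Big|\ge1,\\
G=\int m\jp y^{d+3}|\nabla F|\,d\zeta,\qquad I=\int m|F|^{-1-\eta}|\nabla F|^2\,d\zeta .
\end{gather*}
By (\ref{Fb}) and Lemma \ref{weight}(ii),
\begin{equation}\label{poinc}
|\bar F(s)|\le M+C\jp s,\qquad\int m\jp y^2|F-\bar F(s)|\,d\zeta\le CG .
\end{equation}

\emph{Step 1: a nonnegative kernel.} By Lemma \ref{inv}(ii),
\[
\cL^cU=R^c\cH^cu,\qquad(\partial_t+c\cdot J_0)F=R_1^c\cH^cu .
\]
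The chain rule and (\ref{Phi}) give, with $\varepsilon_1=\varepsilon\mu\eta/8$,
\begin{equation}\label{step1}
\cL^cw(z)\le\int\nu(\zeta)\,\cH^cu(z+\zeta)\,d\zeta-2\varepsilon_1I,\qquad
\nu=m*R^c-\varepsilon\,\big(m\Phi'(F)\big)*R_1^c .
\end{equation}
The last convolution includes a scalar product. By Lemma \ref{weight}(i) and the choice of $N$ and $\varepsilon$, we have $|\nu-m|\le m$. Combining this with the moment assertions in Lemma \ref{inv}(ii) and the evenness of $m_1$, we obtain
\begin{equation}\label{nu}
0\le\nu\le2m,\qquad\Big|\int y\,\nu(s,y)\,dy\Big|\le C\ell\,m_0(s)\quad\text{for every }s .
\end{equation}

\emph{Step 2: the error of freezing the coefficients.} By the heat equation, the gradient of $c\mapsto\cH^cu(t,x)$ is $\tilde P^cF(t+1,x)$. Its second derivatives are therefore bounded by $\cK|F|(t+1,x)$. Expand $\cH^{c(a,x+y)}u(z+\zeta)$ about $c$, and use (b) and (\ref{taylor}):
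\[
\cH^cu(z+\zeta)\le\Big[-\ell\sum_iy_i\,c_i\cdot\tilde P^cF+\ell\,\cK|\nabla F|+\ell^\beta\jp y^2\cK|F|\Big](t+s+1,x+y).
\]

We integrate this against $\nu$, using (\ref{poinc}) and (\ref{nu}). In the first term write $F=\bar F(s+1)+(F-\bar F(s+1))$. The two parts contribute at most $C\ell^2M$ and $C\ell G$. The second term contributes at most $C\ell G$, and the third at most $C\ell^\beta(M+G)$. Since $\ell\le\ell^{\beta/2}$, (\ref{step1}) becomes
\begin{equation}\label{step2}
\cL^cw(z)\le C\ell^\beta M+C\ell^{\beta/2}G-2\varepsilon_1I .
\end{equation}

\emph{Step 3: absorption of $G$.} By the Cauchy--Schwarz inequality,
\[
G^2\le I\int m\jp y^{2d+6}|F|^{1+\eta}\,d\zeta .
\]
Comparing $\jp y^{2d+6}$ with $|F|^\eta$ shows that
\[
\jp y^{2d+6}|F|^{1+\eta}\le|F|^{1+2\eta}+\jp y^{(2d+6)(2+1/\eta)} .
\]
The last term is integrable against $m$ by the choice of $q$. By (\ref{Fb}),
\[
|F|^{1+2\eta}\le C|\bar F(s)|^{1+2\eta}+C\ell^{-4\eta}|F-\bar F(s)| .
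\]
Hence (\ref{poinc}) gives $G^2\le CI\,(M^{1+2\eta}+\ell^{-4\eta}G)$. As $4\eta=\beta/4$,
\begin{equation}\label{G}
G\le CI^{1/2}M^{1/2+\eta}+C\ell^{-\beta/4}I .
\end{equation}
Insert this into (\ref{step2}) and apply Young's inequality. For small $\ell$ we obtain
\begin{equation}\label{step3}
\cL^{c(a,x)}w(z)\le C\ell^\beta M^{1+2\eta}-\varepsilon_1I\qquad\text{for all }a\text{ and }z .
\end{equation}

\emph{Step 4: comparison.} The quantity $M$ depends on $z$, and we have no useful global bound for it. We show that it is bounded at the one point where it is needed.

Let $0<\rho\le\ell^2$, $V_\rho=V-\rho\jp x$ and $\Lambda>0$. The function
\[
V_\rho-w-\Lambda\ell^\beta(n-t)
\]
attains its maximum over $[0,n]\times\R^d$ at some $z=(t,x)$. Suppose that $t<n$. At this point
\[
\nabla w=\nabla V_\rho,\qquad Z:=\partial^2w-\partial^2V_\rho\ge0,\qquad\partial_tw\ge\partial_tV+\Lambda\ell^\beta .
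\]
Choose $a$ with $\cL^{c(a,x)}V(z)=0$. Then $\cL^{c(a,x)}w(z)\ge\Lambda\ell^\beta+\frac\mu2|Z|-C\ell^2$, and (\ref{step3}) gives
\begin{equation}\label{touch}
\Lambda\ell^\beta+\tfrac\mu2|Z|+\varepsilon_1I\le C\ell^\beta M^{1+2\eta}.
\end{equation}
The constants here and below do not depend on $\Lambda$. By (\ref{Fb}), $M^{2\eta}\le C\ell^{-\beta/4}$. Thus (\ref{touch}) and (\ref{G}) imply
\[
|Z|+G\le C\ell^{\beta/4}M .
\]

On the other hand, $Jw=mF-\varepsilon J_0m\Phi(F)$. Placing one derivative on $\Phi(F)$, and any remaining derivative on $m_1$, gives $|J_0m\Phi(F)|(z)\le CG$. Therefore
\[
M\le|Jw(z)|+CG\le C+|Z|+CG\le C+C\ell^{\beta/4}M .
\]
For small $\ell$ this yields $M\le C$, and then $\Lambda\le C$ by (\ref{touch}). Fix $\Lambda$ larger than this constant. The maximum must then be attained at $t=n$.

By (a) and $|Jg|\le C$, we have $|U(n+s,x)-g(x)|+|F(n+s,x)|\le C\jp s$. Since $m_1$ is even, it follows that $w(n,\cdot)\ge g-C$. Letting $\rho\to0$, we find
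\[
V\le w+C+\Lambda n\ell^\beta\le mU+C\ell^{\beta-2}.\qedhere
\]
\end{proof}

\section{One Step Estimate and Proof of the Main Results}

Until the end of Section 4.2 we assume A1 and A2($\beta$) and use the rescaled variables. Let $v_k$ be either $v_k^E$ or $v_k^P$, and write its recursion as $v_k=\cT v_{k+1}$. The operator $\cT$ is monotone and commutes with the addition of constants, so it does not increase distances in the supremum norm. Since $|Jg|\le C$, there is a constant $C_0$ with $|\cT g-g|\le C_0$. Hence $|\cT v_k-v_k|\le C_0$ for $0\le k\le n$. Define
\[
v_k=v_0+C_0|k|\quad(k<0),\qquad v_k=g-C_0(k-n)\quad(k>n),\qquad v(t,x)=v_{\lfloor t\rfloor}(x).
\]
Then, for all integers $k$,
\begin{equation}\label{ext}
\cT v_{k+1}\le v_k,\qquad|\cT v_k-v_k|\le C_0,\qquad|v_{k+1}-v_k|\le C_0 .
\end{equation}

\begin{lemma}\label{onestep}
For both approximations, $v$ satisfies conditions \textup{(a)} and \textup{(b)} of Proposition \ref{lower}.
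\end{lemma}

\subsection{Proof of Lemma \ref{onestep}}

Condition (a) follows from the definition and (\ref{ext}). For the Euler approximation, (\ref{ext}) says that $\cH^{c(a,x)}v(t,x)\le0$. Averaging in time gives (b) with right-hand side zero.

Now consider piecewise constant policies. Fix $a$ and $x$, and let $c=c(a,x)=(\frac12B,b,f)$. Let $X$ be the rescaled diffusion with constant control $a$, started from $x$. Denote its semigroup by $P_s$, and put $\tilde f=\E\int_0^1f(a,\ell X_s)\,ds$. Averaging (\ref{ext}) in time gives
\begin{equation}\label{pcsuper}
P_1u(t+1,x)+\tilde f\le u(t,x).
\end{equation}
We suppress the time variable and prove that, at every time,
\begin{align}
|P_1u+\tilde f-P_1^cu-f|(x)&\le C\ell|\tilde P^c\nabla F|(x)+\ell^\beta\cK\big(|F|+|u-U|\big)(x),\label{os1}\\
|u-U|&\le\cK|F| .\label{os2}
\end{align}
Together with (\ref{pcsuper}), these estimates imply (b).

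Let $p_s(x',y)$ be the density of the increment of the diffusion started from $x'$, and let $p_s^c$ be the density of $P_s^c$. Levi's parametrix construction (see \cite[Chapter 1]{Fr64} and \cite{KM17}) gives the following bounds. For $0<s\le1$ and $\Gamma_s(y)=Cs^{-d/2}e^{-|y|^2/(Cs)}$,
\begin{equation}\label{levi}
|\nabla^jP_s\phi|\le s^{-j/2}\,\Gamma_s|\phi|\quad(j=0,1,2),\qquad
|p_s(x',y)-p_s^{c(a,x')}(y)|\le\ell^{\beta\wedge1}\Gamma_s(y).
\end{equation}

\emph{Proof of (\ref{os1}).} Let $\lambda$ be the affine function tangent to $U$ at $x$, and put $\phi=u-\lambda$. We have $|\E X_s-x|\le C\ell$ and $|J\lambda|\le|F(x)|$. So by (\ref{taylor}),
\[
|P_1\lambda+\tilde f-P_1^c\lambda-f|(x)=\Big|\int_0^1\E[c(a,X_s)-c]\cdot J\lambda\,ds\Big|\le C\ell^\beta|F(x)| .
\]
Taylor's formula with integral remainder gives
\[
[\phi]:=\int e^{-|y|}|\phi(x+y)|\,dy\le\cK\big(|F|+|u-U|\big)(x).
\]
If $\beta\le1$, then $|P_1\phi-P_1^c\phi|(x)\le C\ell^\beta[\phi]$ by (\ref{levi}), and (\ref{os1}) follows.

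Let $\beta>1$. Differentiating $P_s^cP_{1-s}\phi$ in $s$ gives
\[
(P_1\phi-P_1^c\phi)(x)=\int_0^1\!\!\int p_s^c(y)\Big(\ell\sum_iy_ic_i+\varrho(y)\Big)\cdot J_0P_{1-s}\phi(x+y)\,dy\,ds .
\]
The term containing $\varrho$ is bounded by $C\ell^\beta[\phi]$. For $s\le\frac12$ this follows directly from (\ref{levi}). For $s>\frac12$, integrate by parts once in the second-order terms and use (\ref{levi}) with $j=1$.

In the other term, move $J_0$ onto $y_ip_s^c(y)$. The resulting kernel is bounded by $s^{-1/2}\Gamma_s(y)$. By (\ref{levi}) and the Lipschitz continuity of the coefficients,
\[
|P_{1-s}\phi-P^c_{1-s}\phi|(x+y)\le C\ell\jp y\,\Gamma_{1-s}|\phi|(x+y).
\]
We may therefore replace $P_{1-s}$ by $P^c_{1-s}$, with an error of at most $C\ell^2[\phi]$. Since $yp_s^c=s\ell b\,p_s^c-sB\nabla p_s^c$, what remains equals
\[
\frac\ell2\sum_ic_i\cdot(B\nabla+\ell b)_i\,J_0P_1^c\phi(x).
\]
Here $\nabla J_0P_1^c\phi=\tilde P^c\nabla F$ and $|J_0P_1^c\phi(x)|\le C[\phi]$. This proves (\ref{os1}).

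\emph{Proof of (\ref{os2}).} By (\ref{ext}) and $|u-v|\le C$, at each point there is a control $a$ with $|P_1u-u|(x)\le C$. For this $a$, Taylor's formula gives
\[
|P_1^cu-U|(x)=|\tilde P^cU-U|(x)\le\cK|F|(x).
\]
Integration by parts gives $|\tilde P^c\nabla F|\le\cK|F|$. Since $|F|\ge1$, (\ref{os1}) now implies
\[
|u-U|\le\cK|F|+\ell^\beta\cK|u-U| .
\]
Iterate this inequality $\lceil2/\beta\rceil$ times, and bound the last term using $|u-U|\le C\ell^{-2}$. This proves (\ref{os2}) and the lemma. \qed

\subsection{Proof of Theorem \ref{main}}

Extend $V$ by $V(t,\cdot)=V(0,\cdot)+C_0|t|$ for $t<0$ and by $V(t,\cdot)=g-C_0(t-n)$ for $t>n$. Put $e=V-v$. By Proposition \ref{upper} for $v^E$, and by $v^P\le V$ for $v^P$,
\begin{equation}\label{oneside}
e\ge-C\ell^{\beta-2}\quad\text{on }\R^{1+d}.
\end{equation}
It remains to bound $e$ from above at the grid times.

The probability density $\Pi=m*\gamma*\theta$ is even in $y$, and it is comparable with $m$ by (\ref{ratio}). Hence (\ref{scaled}) gives $|\Pi V-V|\le C$. By Lemma \ref{onestep} and Proposition \ref{lower}, $V\le\Pi v+C\ell^{\beta-2}$ for $t\in[0,n]$. Combining this with (\ref{oneside}), we get
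\[
\Pi|e|\le\Pi e+C\ell^{\beta-2}\le C\ell^{\beta-2},\qquad t\in[0,n].
\]
Since $|e(k+s,\cdot)-e(k,\cdot)|\le C$ for $0\le s<1$, it follows that
\[
\int m_1(y)\,|e(k,x+y)|\,dy\le C\ell^{\beta-2},\qquad0\le k\le n .
\]

Let $k<n$, choose any $a\in A$, and let $Y$ be the position after one step from $x$. For both approximations, $Y-x$ has a density bounded by $Cm_1$, a mean bounded by $C\ell$, and a bounded second moment. Therefore
\[
v_k(x)\ge\E v_{k+1}(Y)-C\ge\E V(k+1,Y)-C\ell^{\beta-2}\ge V(k,x)-C\ell^{\beta-2}.
\]
Thus $|V(k,\cdot)-v_k|\le C\ell^{\beta-2}$. Returning to the original variables multiplies this bound by $\ell^2$, which gives $C\delta^{\beta/2}$. \qed

\subsection{Proof of Theorem \ref{deg}}

We begin in the original variables. For a piecewise constant control, let $X$ and $Y$ be the solution and the Euler chain driven by the same Wiener process from the same point. Gronwall's inequality gives $\E|X_s-Y_{\delta\lfloor s/\delta\rfloor}|^2\le C\delta$, uniformly in the control. Hence $|v_k^E-v_k^P|\le C\ell$. Since $v_k^P\le V(k\delta,\cdot)$, it is enough to prove that $V(k\delta,\cdot)\le v_k^E+C\ell$.

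\emph{Step 1: shaking.} Our kernels have unbounded support, so we use Krylov's shaking with a penalty in place of a constraint. For $\Lambda>0$, let $\bar v_n=g$ and
\[
\bar v_k(x)=\sup_{a,t',x'}\Big\{\delta f(a,t',x')+\E\bar v_{k+1}\big(x+b(a,t',x')\delta+\sigma(a,t',x')W_\delta\big)-\Lambda\ell\rho^2\Big\},
\]
where $t'\in[0,T]$, $x'\in\R^d$ and $\rho^2=|t'-k\delta|+|x'-x|^2$. These functions are bounded and lower semicontinuous, and $\bar v_k\ge v_k^E$. We claim that for a suitable constant $\Lambda$,
\begin{equation}\label{shake}
\bar v_k(x)-v^E_k(y)\le C_k\,\omega(x-y),\qquad\omega(x)=(\ell^2+|x|^2)^{1/2},\qquad C_k\le C .
\end{equation}

This holds for $k=n$ with $C_n=K$. For the induction step, note that each coefficient at $(a,t',x')$ differs from its value at $(a,k\delta,y)$ by at most $K(2\rho+|x-y|)$. Let $Z$ be the difference of the positions after the two steps, driven by the same $W_\delta$. Then
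\[
\E|Z|^2\le|x-y|^2+C\delta(\rho^2+|x-y|^2).
\]
By concavity of the square root and $\omega\ge\ell$,
\[
\E\omega(Z)\le(1+C\delta)\,\omega(x-y)+C\ell\rho^2 .
\]
The running rewards differ by at most $C\delta\omega(x-y)+C\ell\rho^2$. So we may take $C_k=(1+C\delta)C_{k+1}+C\delta$, provided that $\Lambda\ge C(C_{k+1}+1)$. The numbers $C_k$ are bounded independently of $\Lambda$, so such a $\Lambda$ exists and (\ref{shake}) follows.

From (\ref{shake}) and the definition of $\bar v_k$ we obtain
\begin{equation}\label{barv}
0\le\bar v_k-v_k^E\le C\ell,\qquad|\bar v_k(x)-\bar v_k(y)|\le C(\ell+|x-y|),\qquad|\bar v_k-\bar v_{k+1}|\le C\ell .
\end{equation}

\emph{Step 2: a smooth supersolution.} Pass to the rescaled variables, and put $\bar v(t,\cdot)=\bar v_k$ with $k=(\lfloor t\rfloor\vee0)\wedge n$. By (\ref{barv}),
\[
|\bar v(z)-\bar v(z')|\le C\ell^{-1}(1+|z-z'|).
\]
The function $w=m\Theta\bar v$ is therefore smooth with bounded derivatives, and $|w-\bar v|\le C\ell^{-1}$.

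Fix $a$ and $z=(t,x)$ with $t\in[0,n]$, and let $c=(\frac12B,b,f)(a,\delta t,\ell x)$. Taking $(t',x')=(\delta t,\ell x)$ in the definition of $\bar v_k$ gives
\[
\cH^c\bar v(t+s,x+y)\le\Lambda\ell\,(1+|s|+|y|^2)\qquad\text{if }0\le t+s<n .
\]
For all other $s$ the left-hand side is at most $C\ell^{-1}$.

By Lemma \ref{inv}(i), $\cL^cw=(m*S^c)\cH^c\bar v$. By Lemma \ref{weight}(i), $0\le m*S^c\le2m$. Hence
\[
\cL^cw(z)\le r(t):=C\ell+C\ell^{-1}\int m_0(s)\,\mathbf 1_{\{t+s\notin[0,n)\}}\,ds ,
\]
and
\[
\int_0^nr(t)\,dt\le Cn\ell+C\ell^{-1}\int|s|\,m_0(s)\,ds\le C\ell^{-1}.
\]

It\^o's formula for $w$ along an arbitrary controlled solution now yields $V\le w+C\ell^{-1}\le\bar v+C\ell^{-1}$. In the original variables, this and (\ref{barv}) give $V(k\delta,\cdot)\le v_k^E+C\ell$. \qed

\subsection{Proof of Proposition \ref{sharp}}

The bound on $|f|_\beta$ follows from $\min(2,|x-y|/\lambda)\le2(|x-y|/\lambda)^{r}$ for $0<r\le1$.

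Use the feedback $a=3/(2+\cos(X_s/\lambda))\in[1,3]$. The function $h(y)=-\frac76\cos y-\frac1{12}\cos2y$ is minimal at $y=0$ and satisfies
\[
\frac{3}{2(2+\cos y)}\,h''(y)=\cos y-\frac14 .
\]
It\^o's formula for $\lambda^2h(X_s/\lambda)$ gives $\E\int_0^T\cos(X_s/\lambda)\,ds\ge T/4$. Thus $V(0,0)\ge\lambda^\beta T/4$.

For every constant $a\ge1$ and every $x$,
\[
\big|\E\cos\big((x+\sqrt a\,W_s)/\lambda\big)\big|\le e^{-s/(2\lambda^2)} .
\]
Since $\delta=16\lambda^2$ and $n\ge10$, it follows that
\[
v_0^P(0)\le2n\lambda^{\beta+2}=\lambda^\beta T/8,\qquad v_0^E(0)\le\lambda^\beta(\delta+Te^{-8})\le\lambda^\beta T/8 .
\]
Finally, $\lambda^\beta\ge\delta^{\beta/2}/16$. \qed

\begin{thebibliography}{99}

\bibitem{BJ07} Barles, G. and Jakobsen, E. R., Error bounds for monotone approximation schemes for parabolic Hamilton--Jacobi--Bellman equations, \textit{Math. Comp.} 76 (2007) 1861--1893.

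\bibitem{DK06} Dong, H. and Krylov, N. V., On the rate of convergence of finite-difference approximations for Bellman equations with constant coefficients, \textit{St. Petersburg Math. J.} 17 (2006) 295--313.

\bibitem{Ev82} Evans, L. C., Classical solutions of fully nonlinear, convex, second-order elliptic equations, \textit{Comm. Pure Appl. Math.} 35 (1982) 333--363.

\bibitem{Fr64} Friedman, A., \textit{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

\bibitem{Ho22} Holland, T., A note on the weak rate of convergence for the Euler--Maruyama scheme with H\"older drift, arXiv:2206.12830.

\bibitem{JPR19} Jakobsen, E. R., Picarelli, A. and Reisinger, C., Improved order 1/4 convergence for piecewise constant policy approximation of stochastic control problems, \textit{Electron. Commun. Probab.} 24 (2019), paper 59.

\bibitem{JM26} Jourdain, B. and Menozzi, S., Weak error for SDEs with additive stable noise and singular drift: choose the test function in the same space as the drift!, arXiv:2604.20323.

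\bibitem{KM17} Konakov, V. and Menozzi, S., Weak error for the Euler scheme approximation of diffusions with non-smooth coefficients, \textit{Electron. J. Probab.} 22 (2017), arXiv:1604.00771.

\bibitem{Kr80} Krylov, N. V., \textit{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{Kr87} Krylov, N. V., \textit{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, 1987.

\bibitem{Kr99} Krylov, N. V., Approximating value functions for controlled degenerate diffusion processes by using piece-wise constant policies, \textit{Electron. J. Probab.} 4 (1999), paper 2.

\bibitem{Kr00} Krylov, N. V., On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients, \textit{Probab. Theory Related Fields} 117 (2000) 1--16.

\bibitem{Kr05} Krylov, N. V., The rate of convergence of finite-difference approximations for Bellman equations with Lipschitz coefficients, \textit{Appl. Math. Optim.} 52 (2005) 365--399.

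\bibitem{Kr14} Krylov, N. V., On the rate of convergence of difference approximations for uniformly nondegenerate elliptic Bellman's equations, \textit{Appl. Math. Optim.} 69 (2014) 431--458.

\bibitem{KD01} Kushner, H. J. and Dupuis, P., \textit{Numerical Methods for Stochastic Control Problems in Continuous Time}, 2nd ed., Springer, 2001.

\bibitem{MP91} Mikulevi\v{c}ius, R. and Platen, E., Rate of convergence of the Euler approximation for diffusion processes, \textit{Math. Nachr.} 151 (1991) 233--239.

\bibitem{MZ10} Mikulevi\v{c}ius, R. and Zhang, C., On the rate of convergence of weak Euler approximation for non-degenerate SDEs, arXiv:1009.4728.

\bibitem{Mi86} Milstein, G. N., Weak approximation of solutions of systems of stochastic differential equations, \textit{Theory Probab. Appl.} 30 (1986) 750--766.

\bibitem{RF16} Reisinger, C. and Forsyth, P. A., Piecewise constant policy approximations to Hamilton--Jacobi--Bellman equations, \textit{Appl. Numer. Math.} 103 (2016) 27--47.

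\bibitem{Sa89} Safonov, M. V., On the classical solution of nonlinear elliptic equations of second order, \textit{Math. USSR-Izv.} 33 (1989) 597--612.

\bibitem{Ta84} Talay, D., Efficient numerical schemes for the approximation of expectations of functionals of the solution of a S.D.E. and applications, \textit{Lecture Notes in Control and Information Sciences} 61 (1984) 294--313.

\bibitem{Wa92} Wang, L., On the regularity theory of fully nonlinear parabolic equations: II, \textit{Comm. Pure Appl. Math.} 45 (1992) 141--178.

\end{thebibliography}
\end{document}
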